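\documentclass[journal,onecolumn,11pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title{Raz's Problem and Orthogonal Matrix Chains:\\ Tight Communication Analysis and\\ Optimal One-Bit Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two players alternately hold the factors of $s=y^\T U_t\cdots U_1x$, where $x,y\in\R^n$ are unit vectors and the $U_i$ are orthogonal matrices. They must find the sign of $s$, given that $|s|\ge\eta\ge n^{-1/2}$. We prove that every randomized interactive protocol needs $\Omega\big(tn(n\eta^2)^{-1/(t+1)}\big)$ bits, with an absolute constant. Forwarding one-bit quantized random projections attains this bound whenever $t=O(\log(2n\eta^2))$. As a consequence, the problem with which Raz separated quantum from classical communication in 1999 has classical complexity $\Theta(n^{3/4})$; the previous lower bound was $\Omega(\sqrt n)$. More generally, for fixed $r$, predicting with margin $\eta$ a measurement on an $n$-dimensional quantum system that is passed $r$ times costs $\Theta(n^{1-1/(2r)}\eta^{-1/r})$ bits. Both bounds come from statistically equivalent Gaussian models of ``signal plus noise'' form.
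\end{abstract}

\section{Introduction}
Quantum communication can reduce the cost of a distributed computation exponentially. A unit vector in $\R^n$ fits into $\lceil\log_2n\rceil$ qubits, and two players can pass it back and forth, rotate it, and finally measure it. The size of the saving is determined by the number of classical bits that the same task requires.

The basic examples fall into two classes. In the one-message \emph{vector in subspace problem} (VSP) \cite{Kremer}, Alice holds a unit vector $x$, Bob holds a subspace $H$ of dimension $n/2$, and they decide whether $x\in H$ or $x\in H^\perp$. In multi-message problems the vector is transformed on its way. The first of these is \emph{Raz's problem} \cite{Raz}: Alice holds $x$ and $H$, Bob holds an orthogonal matrix $U$, and they decide whether $Ux$ lies near $H$ or near $H^\perp$. It gave the first exponential separation between bounded-error quantum and classical communication.

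The one-message problem is now understood. Raz gave an $O(\sqrt n)$ protocol \cite{Raz}, Klartag and Regev proved an $\Omega(n^{1/3})$ lower bound \cite{KR}, and Grupel proved $\Omega(\sqrt n)$ for a restricted class of protocols \cite{Grupel}. Wang recently proved $\Omega(\sqrt n)$ for all protocols \cite{Wang}. For a small margin $\eta$, Gosset and Smolin gave a protocol with $\widetilde O(\sqrt n/\eta)$ bits \cite{GS}. For Raz's problem, in contrast, the bounds $\Omega(\sqrt n)$ and $O(n^{3/4})$ of \cite{Raz} have, to our knowledge, not been improved. Lifting of query lower bounds yields other problems with logarithmic quantum cost and nearly linear classical cost \cite{BS,SSW}, even with exact quantum protocols \cite{Ye}. However, the lifting gadget raises the dimension of the transmitted system to a power. These results therefore do not identify the classical cost for a given dimension and number of messages.

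In this paper, we determine that cost up to a \emph{constant factor}, jointly in the dimension, the margin, and the number of messages, which may grow logarithmically. In particular, Raz's upper bound is optimal. Wu, Ma, Liu, and Swindlehurst developed a two-step framework for linear one-bit precoding \cite{WMLS}: replace the Haar matrices by an equivalent Gaussian model, then reduce that model to a signal plus noise. For the upper bound we apply their argument, which rests on Householder dice \cite{HD}, at every hop of a quantize-and-forward protocol. For the lower bound we carry out two loosely similar steps conditionally on the transcript of an arbitrary protocol. This requires other tools, and their arrangement follows Wang's proof for VSP \cite{Wang}; Section \ref{sec:proof} gives the attribution in detail.

\section{System Model and Problem Formulation}\label{sec:model}
Fix $t\ge1$ and put $D=t+2$. There are $D$ inputs,
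\[
x,\;U_1,\;\dots,\;U_t,\;y,
\]
in positions $0,1,\dots,t+1$, where $x,y\in S^{n-1}$ and $U_i\in O(n)$. Alice holds the inputs in even positions and Bob holds those in odd positions. Let
\begin{equation}\label{eq:model}
z=U_t\cdots U_1x,\qquad s=y^\T z .
\end{equation}
The players are promised that $|s|\ge\eta$, and they must output the sign of $s$ with error probability at most $1/3$ on every such input. They share random coins and may use any number of rounds. Messages are Borel functions, as in \cite{KR}, and the output is determined by the coins and the transcript. Let $R_t(n,\eta)$ be the least worst-case number of bits exchanged. It is nonincreasing in $\eta$ and, by padding, nondecreasing in $n$.

An \emph{$L$-bit decision rule} is a $\pm1$-valued function $F$ that is constant on the cells of a partition of the input space into at most $2^L$ Borel rectangles $\cA\times\cB$. Here $\cA$ and $\cB$ are sets of inputs of Alice and of Bob. Fixing the coins of an $L$-bit protocol gives such a rule, and the lower bound uses nothing else about protocols.

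Model \eqref{eq:model} contains the problems of the introduction. Let $n$ be even and $r\ge1$. Suppose that the players alternately hold a unit vector $v$, orthogonal matrices $W_1,\dots,W_{r-1}$, and the reflection $M$ in an $n/2$-dimensional subspace $H$. With $w=W_{r-1}\cdots W_1v$, they must find the sign of $w^\T Mw$, given that $|w^\T Mw|\ge\eta$. A quantum protocol with $r$ messages of $\lceil\log_2n\rceil$ qubits produces a random sign with mean $w^\T Mw$. Let $S_r(n,\eta)$ be the classical cost. The case $r=1$ is VSP and the case $r=2$ is Raz's problem; the promise that $w$ is within distance $\vartheta$ of $H$ or $H^\perp$ corresponds to $\eta=1-2\vartheta^2$. We have
\begin{equation}\label{eq:equiv}
R_{2r-1}(n/2,\eta)\le S_r(n,\eta)\le R_{2r-1}(n,\eta).
\end{equation}
The right inequality holds because $w^\T Mw=v^\T W_1^\T\cdots W_{r-1}^\T MW_{r-1}\cdots W_1v$ has the form \eqref{eq:model}. For the left one, take an instance of \eqref{eq:model} in dimension $n/2$ with $t=2r-1$, and set
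\[
v=\frac1{\sqrt2}\begin{pmatrix}x\\y\end{pmatrix},\qquad
W_i=\begin{pmatrix}U_i&0\\0&U_{2r-i}^\T\end{pmatrix},\qquad
M=\begin{pmatrix}0&U_r^\T\\U_r&0\end{pmatrix}.
\]
Each of these is known to the appropriate player, $M$ is a reflection of trace zero, and $w^\T Mw=s$.

\emph{Notation.} The letters $c,C$ denote positive absolute constants that may change between occurrences. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\gamma$ for the standard Gaussian measure, and $\|\cdot\|_q$ for the $L^q$ norm. Densities on Euclidean spaces are taken with respect to $\gamma$. The degree-$j$ Hermite component of $f$ is $f_j$. The noise operator $N_\rho f(u)=\E f(\rho u+\sqrt{1-\rho^2}\,g)$, where $g\sim\gamma$, multiplies $f_j$ by $\rho^j$. We use Gaussian hypercontractivity \cite{Janson} in two forms:
\begin{equation}\label{eq:hyper}
\|N_{\sqrt\rho}f\|_2\le\|f\|_{1+\rho}\quad(0\le\rho\le1),\qquad
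\|Q\|_4\le3^{j/2}\|Q\|_2\quad(Q\text{ a polynomial of degree}\le j).
\end{equation}
The \emph{Wick ordering} of a polynomial $q$ is $\wick{q}(u)=\E\,q(u+\ii g)=e^{-\Delta/2}q(u)$. This operation is linear, commutes with translations, factors over disjoint sets of variables, and fixes harmonic polynomials. It maps monomials to Hermite polynomials. Hence, for independent standard Gaussian blocks $X=(X_i)$ and any tensor $W$,
\begin{equation}\label{eq:wick}
\E\,\wick{q}(X)=q(0),\qquad
\Big\|\,\wick{\big\langle W,\textstyle\bigotimes_iX_i^{\otimes j_i}\big\rangle}\,\Big\|_2^2\le|W|^2\prod_ij_i!\,.
\end{equation}

\section{Communication Complexity Analysis}
We state the result and its consequences in Section \ref{sec:main} and prove the lower bound in Section \ref{sec:proof}. The matching protocol is the subject of Section \ref{sec:protocol}.

\subsection{Main Result}\label{sec:main}
\begin{theorem}\label{thm:main}
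There are absolute constants $c,C,n_0$ with the following property. Let $n\ge n_0$, $t\ge1$, and $n^{-1/2}\le\eta\le1$, and put $\delta=(n\eta^2)^{-1/(t+1)}$. Then
\[
c\,tn\delta\;\le\;R_t(n,\eta)\;\le\;C\,tn\delta\left(1+\frac{t}{\log(2n\eta^2)}\right).
\]
\end{theorem}

The formula has a signal-to-noise interpretation. Describing a unit vector with $\delta n$ bits keeps about a fraction $\delta$ of its energy. After $t+1$ hops the signal power is about $\eta^2\delta^{t+1}$, while the noise power is about $1/n$. The theorem says that no use of interaction improves on this balance. At $t=0$ the expression $n\delta$ equals $\eta^{-2}$, the gap-Hamming bound of Chakrabarti and Regev \cite{CR}.

Apply Theorem \ref{thm:main} to both sides of \eqref{eq:equiv}, with margin $\max\{\eta,(n/2)^{-1/2}\}$ on the left. This gives the following.

\begin{corollary}\label{cor:raz}
For even $n\ge2n_0$, $n^{-1/2}\le\eta\le1$, and $1\le r=O(\log(2n\eta^2))$,
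\[
S_r(n,\eta)=\Theta\big(r\,n^{1-1/(2r)}\,\eta^{-1/r}\big).
\]
In particular, Raz's problem has randomized communication complexity $\Theta(n^{3/4})$ for every fixed $0\le\vartheta<1/\sqrt2$.
\end{corollary}

\subsection{Proof of the Lower Bound}\label{sec:proof}
The proof has two main steps. First, we expand the advantage of a decision rule in spherical harmonics and express the term of degree $b$ through the $b$-th power of a multilinear form in Gaussian variables (Proposition \ref{prop:equiv}). Second, we write the Gaussian inputs inside each rectangle as a mixture of deterministic signals plus sub-Gaussian noise, and bound these powers (Proposition \ref{prop:moment}).

The combination of spherical harmonics with a Gaussian moment bound over the whole partition, obtained from signed moments of sub-Gaussian components about a center, is due to Wang \cite{Wang} in the case of VSP. We use no statement from that paper. The additions needed for chains are the reduction of all the Haar matrices to exact powers of one form, and a moment bound for forms of any degree $D$ that loses only a factor $C^D$ per power. Haar and Gaussian matrices were coupled for a related purpose in \cite{EKLM}, and the tail estimate in Lemma \ref{lem:expand} is a quasirandomness argument in the spirit of \cite{GV}.

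Until the last paragraph of this subsection, $n\ge4$ is even.

\subsubsection{Statistically Equivalent Model}
Let $\cH_b\subset(\C^n)^{\otimes b}$ be the space of symmetric traceless tensors, $d_b$ its dimension, and $\Pi_b$ the orthogonal projection onto it. The map $W\mapsto W^\T y^{\otimes b}$ identifies $\cH_b$ with the spherical harmonics of degree $b$. We start from two standard facts \cite{SW,ABR}.

\begin{lemma}\label{lem:harm}
The representations $U\mapsto U^{\otimes b}$ of $O(n)$ on the spaces $\cH_b$ are irreducible and pairwise inequivalent. If $(Y_{b,\alpha})_\alpha$ is a real orthonormal basis of the degree-$b$ harmonics for the uniform probability measure on $S^{n-1}$, then
\[
K_b(y,z):=\sum_\alpha Y_{b,\alpha}(y)Y_{b,\alpha}(z)=\beta_b\,(y^{\otimes b})^\T\Pi_bz^{\otimes b},\qquad
\beta_b=\frac{n(n+2)\cdots(n+2b-2)}{b!}.
\]
\end{lemma}

The projection $\Pi_b$ is not a tensor power, but it is a multiple of an average of tensor powers. Let $E_0\subset\C^n$ be spanned by the vectors $e_{2l-1}+\ii e_{2l}$, $1\le l\le n/2$. This space is \emph{isotropic}: $\zeta^\T\zeta'=0$ for all $\zeta,\zeta'\in E_0$. Let $P$ be the orthogonal projection onto the isotropic space $OE_0$, where $O$ is Haar distributed on $O(n)$.

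\begin{lemma}\label{lem:iso}
Let $d_b'=\binom{n/2+b-1}{b}$. Then $d_b'\le d_b\le2^bd_b'$, and $\Pi_bW=(d_b/d_b')\,\E[P^{\otimes b}]W$ for every symmetric tensor $W$.
\end{lemma}
\begin{proof}
On symmetric tensors, $P^{\otimes b}$ is the orthogonal projection onto the $b$-th symmetric power of $OE_0$. This space has dimension $d_b'$, and it lies in $\cH_b$ by isotropy. Thus the average vanishes on symmetric tensors orthogonal to $\cH_b$. On $\cH_b$ it commutes with $O(n)$ and has trace $d_b'$, so it equals $d_b'/d_b$ times the identity by Schur's lemma. Finally, $d_b\le\binom{n+b-1}{b}\le2^bd_b'$.
\end{proof}

We now define the hard distributions. Let $x$ be uniform and $U_1,\dots,U_t$ be Haar, let $g\sim\gamma$ in $\R^n$, and let $\chi$ be distributed as $|g|$, all independent. For $\rho\in[-1,1]$ put
\begin{equation}\label{eq:planted}
\tilde y=\rho\chi z+\sqrt{1-\rho^2}\,g,\qquad y=\tilde y/|\tilde y|.
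\end{equation}
Write $\E_\rho$ for expectation under this law. The inputs are independent when $\rho=0$, and $y=\pm z$ when $\rho=\pm1$.

\begin{lemma}\label{lem:expand}
For every $L$-bit decision rule $F$ and every integer $\kappa\ge1$,
\[
|\E_\rho F-\E_0F|\le\sum_{b=1}^{\kappa}|\rho|^b\,\big|\E_0[F\,K_b(y,z)]\big|+2^{L/2}\Big(\frac{2\kappa}{n}\Big)^{\kappa t/2}.
\]
\end{lemma}
\begin{proof}
The channel $z\mapsto y$ commutes with rotations, so it multiplies degree-$b$ harmonics by a scalar $\lambda_b$. Let $Y$ be such a harmonic, real and of unit norm, and put $\tilde Y(u)=Y(u/|u|)$. Since $\chi z$ is standard Gaussian, $\lambda_b=\langle\tilde Y,N_\rho\tilde Y\rangle_\gamma$. The function $\tilde Y$ is orthogonal to all polynomials of degree less than $b$, so $|\lambda_b|\le|\rho|^b$. For polynomials $f$ and $h$ in the inputs of Alice and of Bob, expansion in harmonics of $y$ gives
\begin{equation}\label{eq:series}
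\E_\rho[fh]=\sum_{b\ge0}\lambda_b\,\E_0[fh\,K_b(y,z)].
\end{equation}

Define the matrix $\pi_b(U)$ by $Y_{b,\alpha}(Ux)=\sum_{\alpha'}\pi_b(U)_{\alpha\alpha'}Y_{b,\alpha'}(x)$. Then
\[
K_b(y,z)=\sum_{\alpha_0,\dots,\alpha_t}Y_{b,\alpha_t}(y)\,\pi_b(U_t)_{\alpha_t\alpha_{t-1}}\cdots\pi_b(U_1)_{\alpha_1\alpha_0}\,Y_{b,\alpha_0}(x).
\]
Every index occurs in one factor of Alice and in one factor of Bob. By Schur orthogonality the functions $\sqrt{d_b}\,\pi_b(U)_{\alpha\alpha'}$ are orthonormal. Therefore $K_b=d_b^{-t/2}\sum_{\boldsymbol\alpha}\varphi_{b,\boldsymbol\alpha}\psi_{b,\boldsymbol\alpha}$, where $(\varphi_{b,\boldsymbol\alpha})_{b,\boldsymbol\alpha}$ and $(\psi_{b,\boldsymbol\alpha})_{b,\boldsymbol\alpha}$ are orthonormal families of functions of the two players' inputs. For $b>\kappa$ we have $d_b\ge d_\kappa'\ge(n/(2\kappa))^\kappa$. The inequalities of Cauchy--Schwarz and Bessel now give, for all $f,h\in L^2$,
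\begin{equation}\label{eq:tail}
\sum_{b>\kappa}\big|\E_0[fh\,K_b]\big|\le(2\kappa/n)^{\kappa t/2}\,\|f\|_2\|h\|_2 .
\end{equation}

Thus the right side of \eqref{eq:series} is continuous on $L^2\times L^2$. So is the left side, because each player's marginal law does not depend on $\rho$. Indeed, the holder of $y$ does not hold $U_t$, and $y$ is uniform given $x,U_1,\dots,U_{t-1}$. Hence \eqref{eq:series} holds for $f=1_\cA$ and $h=1_\cB$. Sum it over the rectangles with the signs of $F$, and use \eqref{eq:tail} together with $\sum\|1_\cA\|_2\|1_\cB\|_2\le2^{L/2}$.
\end{proof}

Let $X_0,X_{t+1}\in\R^n$ and $X_1,\dots,X_t\in\R^{n\times n}$ have independent standard Gaussian entries. Put
\begin{equation}\label{eq:polar}
x=X_0/|X_0|,\qquad y=X_{t+1}/|X_{t+1}|,\qquad X_i=U_i\Sigma_i,\quad\Sigma_i=(X_i^\T X_i)^{1/2}.
\end{equation}
These inputs have the law \eqref{eq:planted} with $\rho=0$, and they are independent of $|X_0|$, $|X_{t+1}|$, and the $\Sigma_i$. An $L$-bit decision rule becomes an $L$-bit decision rule for $X_A=(X_i)_{i\text{ even}}$ and $X_B=(X_i)_{i\text{ odd}}$. Let $\cP$ be the class of real multilinear forms
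\begin{equation}\label{eq:forms}
p(X)=\Big\langle\bigotimes_{i\text{ even}}X_i,\;T\bigotimes_{i\text{ odd}}X_i\Big\rangle,\qquad\|T\|_{\rm op}\le1 .
\end{equation}

\begin{proposition}[Statistically Equivalent Model]\label{prop:equiv}
For every bounded Borel function $F$ of the inputs and $1\le b\le n$,
\[
\big|\E_0[F\,K_b(y,z)]\big|\le\Big(\frac{3en}{b}\Big)^b\Big(\frac{12}{n}\Big)^{bD/2}\sup_{p\in\cP}\big|\E[F\,\wick{p^b}(X)]\big|.
\]
\end{proposition}
\begin{proof}
The law of $\Sigma=\Sigma_i$ is invariant under conjugation. By Schur's lemma, $\Pi_b\E[\Sigma^{\otimes b}]\Pi_b=c_b\Pi_b$ for a scalar $c_b$. Testing on $\zeta^{\otimes b}$ with $\zeta=(e_1+\ii e_2)/\sqrt2$ gives
\[
c_b=\E\Big(\frac{\Sigma_{11}+\Sigma_{22}}2\Big)^b\ge(\E\sigma)^b,
\]
where $\sigma$ is a uniformly chosen eigenvalue of $\Sigma$. We have $\E\sigma^2=n$ and $\E\sigma^4=n(2n+1)\le3n^2$. By H\"older's inequality, $\E\sigma\ge(\E\sigma^2)^{3/2}/(\E\sigma^4)^{1/2}\ge\sqrt{n/3}$. Thus $c_b\ge(n/3)^{b/2}$, and in the same way $\E\chi^b\ge(n/3)^{b/2}$. Define
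\[
q_b(X)=(X_{t+1}^{\otimes b})^\T\,\Pi_bX_t^{\otimes b}\,\Pi_b\cdots X_1^{\otimes b}\,\Pi_bX_0^{\otimes b}.
\]
Since $\Pi_b$ commutes with $U_i^{\otimes b}$, Lemma \ref{lem:harm} and \eqref{eq:polar} give
\begin{equation}\label{eq:cond}
K_b(y,z)=\frac{\beta_b}{(\E\chi^b)^2c_b^{\,t}}\;\E\big[q_b(X)\,\big|\,x,U_1,\dots,U_t,y\big].
\end{equation}

Let $P_0,\dots,P_t$ be independent copies of $P$. Each $\Pi_b$ in $q_b$ acts on a symmetric tensor, so Lemma \ref{lem:iso} gives
\begin{equation}\label{eq:power}
q_b=(d_b/d_b')^{t+1}\,\E_P\big[p_P^{\,b}\big],\qquad p_P(X)=X_{t+1}^\T P_tX_tP_{t-1}\cdots X_1P_0X_0 .
\end{equation}
The form $p_P$ is of the type \eqref{eq:forms} with a complex operator, namely a tensor product of the $P_i$ or their transposes. This operator has norm one, so $p_{P,\phi}=\operatorname{Re}(e^{\ii\phi}p_P)$ lies in $\cP$ for every real $\phi$.

Moreover, $p_P$ is a polynomial in the entries of $P_0X_0$, $P_iX_iP_{i-1}$, and $X_{t+1}^\T P_t$. By isotropy, the coefficient vectors of any two of these linear forms, equal or not, have bilinear product zero. Hence $p_P^{\,b}$ is harmonic, and
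\begin{equation}\label{eq:real}
p_P^{\,b}=\wick{p_P^{\,b}}=\frac{2^b}{2\pi}\int_0^{2\pi}e^{-\ii b\phi}\;\wick{p_{P,\phi}^{\,b}}\;d\phi .
\end{equation}
Combine \eqref{eq:cond}--\eqref{eq:real} with $\beta_b\le(3en/b)^b$ and $d_b/d_b'\le2^b$.
\end{proof}

\subsubsection{Moment Analysis}
Call a random vector $\xi$ \emph{$k$-regular} if its density is at most $e^k$ and
\[
\E\,e^{\langle v,\xi\rangle}\le2e^{|v|^2}\quad\text{for all }v.
\]
The next lemma puts a conditioned Gaussian vector into signal-plus-noise form. It plays the role of the density-restoring partitions of \cite{GPW} and of the cleanup step of \cite{GSTW}.

\begin{lemma}\label{lem:decomp}
Let $k\ge3$ and let $0\le f\le1$ be a Borel function on a Euclidean space. Then $f=\sum_lw_l\varphi_l+f_*$, where the sum is at most countable, $w_l>0$, $f_*\ge0$, and $\int f_*\,d\gamma\le e^{3-k}$. Each $\varphi_l$ is the density of a vector $m_l+\xi_l$, with $m_l$ deterministic, $|m_l|^2\le8k$, and $\xi_l$ $k$-regular.
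\end{lemma}
\begin{proof}
Suppose that $\int f\,d\gamma>e^{3-k}$. We first find one density $\varphi$ of the stated kind and $w>0$ with $w\varphi\le f$. Let $\mu$ be the probability measure proportional to $f\gamma$, and let
\[
\Lambda(\theta)=\log\int e^{\langle\theta,u\rangle}\mu(du)\le k-3+|\theta|^2/2 .
\]
Choose $\theta$ to maximize $\Lambda(\theta)-|\theta|^2$. Then $\Lambda(\theta)\ge|\theta|^2$, so $|\theta|^2\le2k$. Put $m=2\theta$, and let $m+\xi$ have the law $e^{\langle\theta,u\rangle-\Lambda(\theta)}\mu(du)$. By maximality,
\[
\E\,e^{\langle v,\xi\rangle}=e^{\Lambda(\theta+v)-\Lambda(\theta)-2\langle\theta,v\rangle}\le e^{|v|^2}.
\]
The density of $\xi$ at $u$ is at most
\[
e^{k-3}\,e^{\langle\theta,u+m\rangle-\Lambda(\theta)}\,e^{-\langle m,u\rangle-|m|^2/2}\le e^{k-3-|\theta|^2-\langle\theta,u\rangle}.
\]
The event $|\langle\theta,\xi\rangle|\le|\theta|^2+2$ has probability at least $1-2e^{-2}>1/2$. Conditioned on it, $\xi$ is $k$-regular. The exponential tilt is bounded on this event, so the conditioned density $\varphi$ of $m+\xi$ is at most a constant multiple of $f$.

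Now subtract such pieces repeatedly while the remainder has mass above $e^{3-k}$, each time with a weight at least half the supremum of the feasible weights. If the process is infinite, the weights tend to zero. The limiting remainder then has mass at most $e^{3-k}$, since otherwise one fixed piece would have been feasible at every step.
\end{proof}

For a general density bounded by $e^k$, hypercontractivity bounds the sum in the next lemma by $e^{O(\rho k)}$. Regularity replaces $\rho$ by $\rho^2$. The statement is related to the level inequalities of Talagrand \cite{Tal} and of Keller and Kindler \cite{KK}. The device of adding Gaussian noise to a short vector, so that it carries little information, is familiar from PAC-Bayesian proofs such as \cite{AA}.

\begin{lemma}\label{lem:stab}
If $f$ is the density of a $k$-regular vector $\xi$ and $0\le\rho\le1/3$, then
\[
\sum_{j\ge0}(\rho/2)^j\|f_j\|_2^2\le\exp(10\rho^2k+2).
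\]
\end{lemma}
\begin{proof}
Let $g,g',g''$ be independent standard Gaussian vectors, independent of $\xi$. Put $Z=(\xi+g)/\sqrt2$ and $Z'=(\xi-g)/\sqrt2$. The density of $Z$ is the smooth positive function $h=N_{1/\sqrt2}f$, and the sum in the lemma equals $e^{\Phi(\rho)}$ with $\Phi(\rho)=\log\|N_{\sqrt\rho}h\|_2^2$. Differentiating $h(u)=\int f((u+u')/\sqrt2)\,\gamma(du')$ gives
\[
\theta(u):=\nabla\log h(u)=\E[Z'\mid Z=u].
\]
Given $Z=u$, the density of $Z'$ is at most $e^k/h(u)$. Jensen's inequality applied to $e^{\langle\theta(u),Z'\rangle}$ therefore gives $h(u)e^{|\theta(u)|^2/2}\le e^k$.

Let $V=\theta(Z)+g'$. The pair $(Z,V)$ has density $J(u,v)=h(u)e^{\langle\theta(u),v\rangle-|\theta(u)|^2/2}$. Using Jensen's inequality again for the second estimate, we obtain
\begin{equation}\label{eq:V}
\|J\|_2^2=\int h^2e^{|\theta|^2}d\gamma\le e^{2k},\qquad
\E\,e^{\langle w,V\rangle}\le e^{|w|^2/2}\,\E\,e^{\langle w,Z'\rangle}\le2e^{5|w|^2/4}.
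\end{equation}

Let $Y=\sqrt\rho\,Z+\sqrt{1-\rho}\,g''$. Its density is $\psi=N_{\sqrt\rho}h$, and the density of $(Y,V)$ is $\Psi(\cdot,v)=N_{\sqrt\rho}J(\cdot,v)$. Let $\nu$ be the density of $V$, and put
\[
a(u)=\E[V\mid Y=u]=N_{\sqrt\rho}\nabla h(u)/\psi(u).
\]
Since $\sum_jj\rho^{j-1}\|h_j\|_2^2=\|N_{\sqrt\rho}\nabla h\|_2^2$, we have
\begin{equation}\label{eq:deriv}
\Phi'(\rho)=\|\psi\|_2^{-2}\int\psi^2|a|^2\,d\gamma .
\end{equation}
Let $I(u)$ be the relative entropy of the law of $V$ given $Y=u$ with respect to the law of $V$. The Gibbs variational inequality and \eqref{eq:V} give $\langle w,a(u)\rangle\le I(u)+\log2+5|w|^2/4$. The choice $w=2a(u)/5$ yields
\begin{equation}\label{eq:transport}
|a(u)|^2\le5I(u)+5\log2 .
\end{equation}

Jensen's inequality for the probability density $\psi\Psi/\|\psi\|_2^2$, together with $\|\psi\|_2\ge1$, gives
\[
\|\psi\|_2^{-2}\int\psi^2I\,d\gamma=\iint\frac{\psi\Psi}{\|\psi\|_2^2}\log\frac{\Psi}{\psi\nu}\,d\gamma\,d\gamma\le\log\int\frac{\|\Psi(\cdot,v)\|_2^2}{\nu(v)}\,\gamma(dv).
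\]
Put $\tau=2\rho/(1+\rho)\le1/2$. By \eqref{eq:hyper} and interpolation between $L^1$ and $L^2$,
\[
\|\Psi(\cdot,v)\|_2\le\|J(\cdot,v)\|_{1+\rho}\le\nu(v)^{1-\tau}\|J(\cdot,v)\|_2^{\tau}.
\]
By H\"older's inequality, the integral under the logarithm is therefore at most
\[
\int\nu(v)^{1-2\tau}\|J(\cdot,v)\|_2^{2\tau}\,\gamma(dv)\le\|J\|_2^{2\tau}\le e^{4\rho k}.
\]
Now \eqref{eq:deriv} and \eqref{eq:transport} give $\Phi'(\rho)\le20\rho k+5\log2$. Integrate from $\Phi(0)=0$.
\end{proof}

From here on, $\kappa\ge2$ is an even integer and $k=3\kappa D$. A signal $m$ from Lemma \ref{lem:decomp} can make $p(m)$ as large as $\kappa^{D/2}$. The next lemma shows that the contribution of the noise is smaller by a factor $\sqrt\kappa$.

\begin{lemma}\label{lem:local}
Let $p\in\cP$ and $|m|^2\le16k$, and let $\xi=(\xi_A,\xi_B)$ have independent $k$-regular components. Put $\tilde p(X)=p(m+X)-p(m)$. There is an absolute constant $C_1\ge1$ such that, with $K=C_1^D\kappa^{(D-1)/2}$,
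\[
\big|\E\,\wick{\tilde p^{\,a}}(\xi)\big|\le(K\sqrt a)^a\qquad\text{for all integers }1\le a\le\kappa .
\]
\end{lemma}
\begin{proof}
We first treat one player. Let $f$ be the density of $\xi_A$, and let $Q$ be a real polynomial of degree at most $j\le aD$. Apply Lemma \ref{lem:stab} with $\rho=\frac13\sqrt{a/\kappa}$, and then \eqref{eq:hyper}:
\[
\E\,Q(\xi_A)^2\le\Big\|\sum_{l\le2j}f_l\Big\|_2\|Q\|_4^2\le(6/\rho)^je^{5\rho^2k+1}\|Q\|_2^2 .
\]
Since $\rho^2k=aD/3$, this gives
\begin{equation}\label{eq:L2}
\big(\E\,Q(\xi_A)^2\big)^{1/2}\le C^{aD}(\kappa/a)^{j/4}\|Q\|_2 .
\end{equation}

Next let $\ell=\langle u,\cdot\rangle$ with $|u|=1$, and let $q$ be a real polynomial of degree at most $j$. Comparing coefficients of $\lambda^e$ in $\wick{\exp(\lambda\ell)\,q}(X)=\exp(\lambda\ell(X)-\lambda^2/2)\,\wick{q}(X-\lambda u)$ gives, for an integer $e\ge0$,
\[
\wick{\ell^eq}=\sum_{l=0}^e(-1)^l\binom el\,\wick{\ell^{e-l}}\;\partial_u^l\,\wick{q}.
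\]
For $l\le a$, the sub-Gaussian bound on $\xi_A$ gives $(\E\,\wick{\ell^l}(\xi_A)^2)^{1/2}\le(C\sqrt a)^l$. The Hermite expansion gives $\|\partial_u^l\,\wick{q}\|_2\le j^{l/2}\|\wick{q}\|_2$. Apply the Cauchy--Schwarz inequality and \eqref{eq:L2} to each term. For $e\le a$ we have $(C\sqrt a+\sqrt{aD})^e\le C^{aD}a^{e/2}$, so
\[
\big|\E\,\wick{\ell^eq}(\xi_A)\big|\le C^{aD}a^{e/2}(\kappa/a)^{j/4}\|\wick{q}\|_2 .
\]
Take $q=\langle W,\bigotimes_{i\text{ even}}X_i^{\otimes j_i}\rangle$ with $|W|=1$, $j_i\le a$, and $j=\sum j_i$. Then $\|\wick{q}\|_2\le a^{j/2}$ by \eqref{eq:wick}. Maximizing over $W$ and rescaling $u$, we obtain for every vector $u$
\begin{equation}\label{eq:tensor}
\Big|\,\E\;\wick{\langle u,X_A\rangle^e\textstyle\bigotimes_{i\text{ even}}X_i^{\otimes j_i}}\,(\xi_A)\Big|\le C^{aD}(\sqrt a\,|u|)^e(a\kappa)^{j/4}.
\end{equation}
The same bound holds for Bob.

We now expand $\tilde p=\sum_{S\ne\emptyset}p_S$, where $p_S$ is obtained from $p$ by inserting $m_i$ in every position $i\notin S$. The form $p_S$ is of the type \eqref{eq:forms} in the blocks of $S$. Since $|m_i|\le\sqrt\kappa\exp(|m_i|^2/(2\kappa))$ and $|m|^2\le48\kappa D$, its operator $T_S$ satisfies
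\[
\|T_S\|_{\rm op}\le\prod_{i\notin S}|m_i|\le C^D\kappa^{(D-|S|)/2}.
\]
The terms with $|S|=1$ add up to $\langle u_A,X_A\rangle+\langle u_B,X_B\rangle$, where $|u_A|,|u_B|\le C^D\kappa^{(D-1)/2}$. Thus $\tilde p^{\,a}$ is a sum of at most $2^{aD}$ products
\[
\langle u_A,X_A\rangle^e\,\langle u_B,X_B\rangle^{e'}\,p_{S_1}\cdots p_{S_l},\qquad e+e'+l=a,\quad|S_1|,\dots,|S_l|\ge2 .
\]
Both the Wick ordering and the expectation factor over the two players. Hence the expected Wick ordering of such a product is the pairing of two tensors of the type \eqref{eq:tensor}, one for each player, through $T_{S_1}\otimes\dots\otimes T_{S_l}$. Apart from an overall factor $C^{aD}$, each linear factor contributes at most $C^D\sqrt a\,\kappa^{(D-1)/2}$, and each factor $p_S$ contributes at most
\[
C^D\kappa^{(D-|S|)/2}(a\kappa)^{|S|/4}=C^D\kappa^{D/2}(a/\kappa)^{|S|/4}\le C^D\sqrt a\,\kappa^{(D-1)/2}.
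\]
Multiplying these $a$ contributions proves the lemma.
\end{proof}

The signal term $p(m)$ may be large on a single rectangle. It is small on average because the rectangles fill the whole space.

\begin{proposition}[Moment Analysis]\label{prop:moment}
Let $F$ be a $\kappa D$-bit decision rule for $(X_A,X_B)$. For $p\in\cP$ and $1\le b\le\kappa$,
\[
\big|\E[F\,\wick{p^b}(X)]\big|\le(18Kb)^b .
\]
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:decomp} to $1_\cA$ and $1_\cB$ for every rectangle, with remainders $f_*$ and $h_*$, and write
\[
1_\cA1_\cB=(1_\cA-f_*)(1_\cB-h_*)+f_*1_\cB+(1_\cA-f_*)h_* .
\]
By \eqref{eq:wick} and \eqref{eq:forms}, $|\E[f(X_A)h(X_B)\,\wick{p^b}]|\le(b!)^{D/2}\|f\|_2\|h\|_2$ for all $f,h\in L^2$. Summed in absolute value over all rectangles, the last two terms thus contribute at most
\begin{equation}\label{eq:rest}
2^{\kappa D+1}e^{(3-k)/2}\,b^{bD/2}\le b^{bD/2}\le(K\sqrt b)^b .
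\end{equation}

The first terms split into countably many pieces $\omega$ with weights $w_\omega$ of total at most one. Each piece is the law of a vector $m_\omega+\xi_\omega$ that satisfies the hypotheses of Lemma \ref{lem:local}, and $F$ is constant on it. Wick ordering commutes with translations, so
\begin{equation}\label{eq:binom}
\E\,\wick{p^b}(m_\omega+\xi_\omega)=p(m_\omega)^b+\sum_{a=1}^b\binom ba\,p(m_\omega)^{b-a}\varepsilon_{\omega,a},\qquad|\varepsilon_{\omega,a}|\le(K\sqrt a)^a .
\end{equation}
Put $M_b=(\sum_\omega w_\omega|p(m_\omega)|^b)^{1/b}$. This quantity is finite and nondecreasing in $b$.

Let $b$ be even. By \eqref{eq:wick}, $\E\,\wick{p^b}(X)=p(0)^b=0$. Summing \eqref{eq:binom} with the weights $w_\omega$ and using \eqref{eq:rest}, we get
\[
M_b^b\le\sum_{a=1}^b\binom baM_b^{b-a}(K\sqrt a)^a+(K\sqrt b)^b .
\]
If $M_b>8Kb$, then dividing by $M_b^b$ and using $\binom ba\le(eb/a)^a$ would give $1\le\sum_{a\ge1}(e/8)^a+1/8<1$. Hence $M_b\le8Kb$ for even $b\le\kappa$. Since $\kappa$ is even, $M_b\le16Kb$ for all $b\le\kappa$. Finally, \eqref{eq:rest} and \eqref{eq:binom} give
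\[
\big|\E[F\,\wick{p^b}]\big|\le(M_b+K\sqrt b)^b+(K\sqrt b)^b\le(18Kb)^b .\qedhere
\]
\end{proof}

\subsubsection{Completion of the Proof}
Let $\kappa\le n$, and let $F$ be a $\kappa D$-bit decision rule. Lemma \ref{lem:expand} and Propositions \ref{prop:equiv} and \ref{prop:moment} give an absolute constant $C_2\ge1$ such that
\begin{equation}\label{eq:adv}
|\E_\rho F-\E_0F|\le\sum_{b=1}^{\kappa}\left(C_2^D|\rho|\sqrt n\,\Big(\frac\kappa n\Big)^{(t+1)/2}\right)^b+\Big(\frac{16\kappa}n\Big)^{\kappa t/2}.
\end{equation}
For the last term we used $D\le3t$.

Put $c_0=1/(400C_2^3)$, and let $\kappa$ be the largest even integer not exceeding $c_0n\delta$. Since $n^{-1/2}\le\delta\le1$, we have $2\le\kappa\le c_0n$ and $\kappa\ge c_0n\delta/2$ once $n$ exceeds an absolute constant. Take $\rho=\min\{1,10\eta\}$. Because $\eta\sqrt n\,\delta^{(t+1)/2}=1$ and $D\le3(t+1)/2$, the ratio of the geometric series in \eqref{eq:adv} is at most $10(C_2^3c_0)^{(t+1)/2}\le1/40$. The last term is at most $16c_0\le1/25$. Applying \eqref{eq:adv} to $\rho$ and to $-\rho$, we conclude that
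\begin{equation}\label{eq:small}
\E_\rho F-\E_{-\rho}F<0.2 .
\end{equation}

Under the law \eqref{eq:planted} with parameter $\rho$, we have $s\ge\eta$ with probability at least $0.99$. This is clear if $\rho=1$. Otherwise $\rho=10\eta$, and for large $n$ the events $\chi\ge\sqrt n/2$, $|\tilde y|\le2\sqrt n$, and $g^\T z\ge-3$ hold together with probability at least $0.99$. They imply $s\ge(5\eta\sqrt n-3)/(2\sqrt n)\ge\eta$. The case of $-\rho$ is symmetric.

For a protocol with error at most $1/3$, the mean outputs under $\rho$ and $-\rho$ therefore differ by at least $2(0.99/3-0.01)=0.64$. If the protocol used at most $\kappa D$ bits, some fixing of its coins would contradict \eqref{eq:small}. Hence $R_t(n,\eta)>\kappa D\ge c_0tn\delta/2$.

For odd $n$, apply this bound in dimension $n-1$ with margin $\max\{\eta,(n-1)^{-1/2}\}$, which changes $n\delta$ by at most a constant factor. This proves the lower bound in Theorem \ref{thm:main}.\hfill$\square$

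\section{Optimal One-Bit Protocol}\label{sec:protocol}
We now show that linear processing followed by one-bit quantization attains the lower bound. Forwarding a weakly correlated description of the current vector is Raz's idea \cite{Raz}. The analysis below is the reflector computation of \cite{WMLS}, repeated at each hop.

Let $V_0,\dots,V_t\in\R^{\kappa\times n}$ be public matrices with independent standard Gaussian entries, and put $v_0=x$. At hop $i=0,\dots,t$, the holder of position $i$ knows a unit vector $v_i$ and sends the $\kappa$ bits $\operatorname{sgn}(V_iv_i)$. The other player forms
\[
\hat v_i=\frac{V_i^\T\operatorname{sgn}(V_iv_i)}{|V_i^\T\operatorname{sgn}(V_iv_i)|}
\]
and, if $i<t$, sets $v_{i+1}=U_{i+1}\hat v_i$. After the last hop, the holder of $y$ announces the sign of $\hat s=y^\T\hat v_t$. The protocol uses $(t+1)\kappa+1$ bits.

\begin{theorem}\label{thm:protocol}
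Let $n\ge2$ and $\kappa\ge4$. On every input with $|s|\ge\eta$, the error probability of this protocol is at most
\[
\frac{(1+9n/\kappa)^{t+1}-1}{(n-1)\eta^2}.
\]
\end{theorem}
\begin{proof}
For a unit vector $v$, let $R(v)=(v,\;B(v))$ be the Householder reflector that maps $e_1$ to $v$, with $R(e_1)=I$. As in \cite{HD,WMLS}, we generate $V_i$ only when $v_i$ is known:
\[
V_i=(h_i,\;G_i)\,R(v_i)^\T ,
\]
where $h_i\in\R^\kappa$ and $G_i\in\R^{\kappa\times(n-1)}$ are fresh standard Gaussians. By rotation invariance, $V_i$ is standard Gaussian and independent of the past, so the law of the protocol is unchanged. Now $V_iv_i=h_i$. With $|\cdot|_1$ denoting the $\ell_1$ norm,
\[
V_i^\T\operatorname{sgn}(V_iv_i)=|h_i|_1\,v_i+\sqrt\kappa\,B(v_i)g_i,\qquad g_i=G_i^\T\operatorname{sgn}(h_i)/\sqrt\kappa ,
\]
and $g_i$ is standard Gaussian and independent of $h_i$. Thus
\[
\hat v_i=\alpha_iv_i+\sqrt{1-\alpha_i^2}\;B(v_i)\frac{g_i}{|g_i|},\qquad\alpha_i=\Big(1+\frac{\kappa|g_i|^2}{|h_i|_1^2}\Big)^{-1/2},
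\]
where the gains $\alpha_i$ and the directions $g_i/|g_i|$ are all independent.

Put $y_i=U_{i+1}^\T\cdots U_t^\T y$ and $s_i=y_i^\T v_i$ for $i\le t$, and put $s_{t+1}=\hat s$. Then $s_0=s$ and
\[
s_{i+1}=y_i^\T\hat v_i=\alpha_is_i+\sqrt{1-\alpha_i^2}\;\varepsilon_i,\qquad\varepsilon_i=y_i^\T B(v_i)g_i/|g_i| .
\]
Given all the gains, the $\varepsilon_i$ are martingale differences with variance at most $1/(n-1)$. We arrive at the scalar model $\hat s=A\,s+\varepsilon$, where $A=\prod_i\alpha_i>0$ and
\[
\E[\varepsilon^2\mid\alpha_0,\dots,\alpha_t]\le\frac1{n-1}\sum_i(1-\alpha_i^2)\prod_{l>i}\alpha_l^2=\frac{1-A^2}{n-1}.
\]
An error requires $|\varepsilon|\ge A\eta$. By Chebyshev's inequality, its probability is at most $(\E A^{-2}-1)/((n-1)\eta^2)$.

It remains to bound $\E A^{-2}=(\E\alpha_0^{-2})^{t+1}$. For a standard normal scalar $h$, we have $\E|h|^{-1/2}=2^{-1/4}\Gamma(1/4)/\sqrt\pi<\sqrt3$. The arithmetic--geometric mean inequality and Jensen's inequality give, for $\kappa\ge4$,
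\[
\E\big(|h_0|_1/\kappa\big)^{-2}\le\big(\E|h|^{-2/\kappa}\big)^\kappa\le\big(\E|h|^{-1/2}\big)^4<9 .
\]
Hence $\E\alpha_0^{-2}\le1+9n/\kappa$.
\end{proof}

To obtain the upper bound in Theorem \ref{thm:main}, put
\[
u=\frac{\log(1+n\eta^2/4)}{t+1},\qquad\kappa=\Big\lceil\frac{9n}{e^u-1}\Big\rceil .
\]
For $n\ge4$ we have $\kappa\ge4$, and the error probability is at most $n/(4(n-1))\le1/3$. Moreover,
\[
\frac1{e^u-1}\le e^{-u}\Big(1+\frac1u\Big),\qquad e^{-u}\le2\delta,\qquad\log(1+n\eta^2/4)\ge c\log(2n\eta^2),
\]
the last because $n\eta^2\ge1$. So $(t+1)\kappa+1$ obeys the stated bound, and Theorem \ref{thm:main} is proved.

\section{Comparison of Results}
The table lists special cases of Corollary \ref{cor:raz} next to the earlier bounds that we know for them. The first row is Wang's theorem. The second shows that the scheme of Gosset and Smolin is optimal up to its logarithmic factors, even against interactive protocols. In the last row, an exact quantum protocol uses $O(\log^2n)$ qubits, while classical players need on the order of $n$ bits for each quantum message.

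\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\hline
Problem & Earlier bounds & Corollary \ref{cor:raz}\\
\hline
$r=1$, $\eta=1$ (VSP) & $\Theta(\sqrt n)$ \cite{Raz,Wang} & $\Theta(\sqrt n)$\\
$r=1$, $\eta\ge n^{-1/2}$ & $\Omega(\sqrt n+\eta^{-2})$ \cite{Wang,CR}, \ $\widetilde O(\sqrt n/\eta)$ \cite{GS} & $\Theta(\sqrt n/\eta)$\\
$r=2$, fixed $\eta$ (Raz's problem) & $\Omega(\sqrt n)$, \ $O(n^{3/4})$ \cite{Raz} & $\Theta(n^{3/4})$\\
fixed $r\ge3$, fixed $\eta$ & $\Omega(\sqrt n)$ \cite{Raz} & $\Theta(n^{1-1/(2r)})$\\
$r=\lceil\log n\rceil$, $\eta=1$ & $\Omega(\sqrt n)$ \cite{Raz} & $\Theta(n\log n)$\\
\hline
\end{tabular}
\end{center}

\section{Conclusion}
We have determined the randomized communication complexity of alternating orthogonal matrix chains up to a constant factor, for every margin $\eta\ge n^{-1/2}$ and every length $t=O(\log(2n\eta^2))$. Raz's problem needs $\Theta(n^{3/4})$ bits, and forwarding one-bit quantized projections is order-optimal among all interactive protocols. For longer chains the lower bound $\Omega(tn)$ remains valid, but our upper bound no longer matches it. The exact order in that range is left open.

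\end{document}
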